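\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,a4wide}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\let\epsilon\varepsilon
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\TestF}{\mathrm{TestF}}
\newcommand{\LIP}{\mathrm{LIP}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\capa}{\mathrm{Cap}}
\newcommand{\DD}{\mathrm{D}}
\newcommand{\XX}{\mathsf{X}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\mass}{\mathsf{m}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
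\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\defeq}{\mathrel{\mathop:}=}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Chain rule along $\BV$ vector fields]{The chain rule along $\BV$ vector fields\\ and Lagrangian flows on $\RCD(K,\infty)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Ambrosio's theorem on the transport equation with $\BV$ velocity (\cite{Amb04}) holds on every $\RCD(K,\infty)$ space. If the covariant derivative of $b$ is a measure and its divergence is integrable, then $\partial_t+b\cdot\nabla$ obeys the general chain rule on bounded vector valued functions, for every Lipschitz nonlinearity. This gives uniqueness for the continuity equation and well-posedness of regular Lagrangian flows, and takes the theory of \cite{AT14} from Sobolev to $\BV$ vector fields.

We replace anisotropic convolutions by resolvents of diffusions with drift. The argument is dimension free and uses neither charts nor blow-ups.
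\end{abstract}
\maketitle

\section*{Introduction}
The theory of ordinary differential equations with non-smooth velocity rests on a chain rule. Let $b\in L^1(I;\BV_{loc}(\RR^n,\RR^n))$ have locally integrable divergence and, for $u\in L^\infty(I\times\RR^n,\RR^m)$, consider the distribution
$$\DD_bu\defeq\partial_tu+\dive(u\otimes b)-u\dive b,$$
which stands for $\partial_tu+b\cdot\nabla u$. If $\DD_bu$ is a locally integrable function, then
\begin{equation}\label{introeq}
\DD_b(\varphi\circ u)=\nabla\varphi(u)\cdot\DD_bu\qquad\text{for every }\varphi\in C^1(\RR^m).
\end{equation}
This is the renormalization theorem of Ambrosio (\cite{Amb04}), which followed the Sobolev case of DiPerna and Lions (\cite{DL89}). In the chain rules of Vol'pert and of Ambrosio and Dal Maso (\cite{ADM90}) the function is $\BV$ and the direction of differentiation is smooth. In \eqref{introeq} the direction is $\BV$ and the function has no regularity at all. This is why \eqref{introeq} applies to arbitrary bounded solutions of the continuity equation and gives uniqueness of the flow of $b$.
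\medskip

Ambrosio and Trevisan (\cite{AT14}) extended the Sobolev theory to $\RCD(K,\infty)$ spaces, and their flows have become a basic tool in the structure theory, see e.g.\ \cite{BS20}. A calculus for $\BV$ functions on $\RCD$ spaces has been developed as well (\cite{ABS19,BPS23,BG22}), up to the general chain rule of Brena and Gigli in finite dimension (\cite{BG23}). It is natural to ask whether the two theories meet, that is, whether $\BV$ vector fields on $\RCD(K,\infty)$ spaces have a unique flow. The closest result is due to Trevisan (\cite{Tre15}), who treated the Wiener space by means of its linear and Gaussian structure.

The obstruction is the following. The proof in \cite{AT14} regularizes $u$ with the heat flow, which is isotropic. For a $\BV$ field this only bounds the error in \eqref{introeq} by a multiple of the singular part of $|\DD b|$. In \cite{Amb04}, following an idea of Bouchut (\cite{Bou01}), the error is removed by convolution with very anisotropic kernels, adapted to the polar of $\DD b$. Convolutions are made of translations, and an $\RCD(K,\infty)$ space has none. In general it is not even locally compact.
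\medskip

We describe our substitute first in $\RR^n$, with $\dive b=0$. To prove \eqref{introeq} one needs regularizing operators $R$, close to the identity, for which the commutator
$$\cE_R(f,g)=\int\big(g\,b\cdot\nabla Rf+f\,b\cdot\nabla R^*g\big)\dd x$$
is small whenever $|f|,|g|\le1$. Pretend that $\DD b=M\mu$ for a constant matrix $M$, and consider the resolvents $S_h\defeq(1-r\,h\cdot\nabla)^{-1}$, where $h\in\RR^n$ and $r$ is small. The commutator of $b\cdot\nabla$ with $h\cdot\nabla$ is $-\mu\,Mh\cdot\nabla$, and the derivative of $h\mapsto S_h$ in direction $z$ is $r\,z\cdot\nabla S_h^2$. Hence, formally,
\begin{align*}
\cE_{S_h^2}(f,g)&=-\int\big(S_{-h}g\;rMh\cdot\nabla S_h^2f-S_hf\;rMh\cdot\nabla S^2_{-h}g\big)\dd\mu\\
&=-Mh\cdot\nabla_h\int S_hf\;S_{-h}g\dd\mu .
\end{align*}
So the commutator of the \emph{square} of the resolvent is an exact derivative in $h$. Averaging against a probability density $\rho(h)$ bounds it by $\|\dive(\rho Mh)\|_{L^1}\,\mu(\RR^n)$, and a lemma of Alberti makes this as small as we wish.

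On an $\RCD(K,\infty)$ space we replace $h\cdot\nabla$ by the derivative along $\sum_{i=1}^kh_i\nabla H_i$, where the $H_i$ are test functions, and we add a small viscosity. Two difficulties appear. First, these operators do not commute. The resulting errors involve $\Hess H_i$, which is only defined almost everywhere, while they must be integrated against the singular measure $\mu$. We show that they converge to zero weakly in $W^{1,2}$, and this is enough because $\mu$ does not charge sets of zero capacity. Second, the polar of $\DD b$ can only be approximated with $k\to\infty$, so the estimates must not depend on $k$. For this we use Bochner's inequality and, as in \cite{Tre15}, a Gaussian form of Alberti's lemma.
\medskip

Our main result is the following (Theorem \ref{mainthm} and Corollary \ref{flows}). The class $\BV_{loc}(T\XX)$ is defined in Section \ref{secprel} by integration by parts. In $\RR^n$ it is $\BV_{loc}\cap L^2_{loc}$.

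\begin{thm*}
Let $(\XX,\dist,\mass)$ be an $\RCD(K,\infty)$ space and let $b\in L^1((0,T);\BV_{loc}(T\XX))$ have locally integrable divergence. Let $u\in L^\infty((0,T)\times\XX)^m$ be such that $\DD_bu$ is locally integrable. Then every $\varphi\in\LIP(\RR^m)$ is differentiable at $u(t,x)$ in direction $\DD_bu(t,x)$ for a.e.\ $(t,x)$, and
$$\DD_b(\varphi\circ u)=\partial_{\DD_bu}\varphi(u).$$
If moreover $|b|,\dive b\in L^1((0,T);L^2(\mass))$ and $(\dive b)^-\in L^1((0,T);L^\infty(\mass))$, then $b$ has a unique regular Lagrangian flow.
\end{thm*}

The passage from $C^1$ to Lipschitz functions $\varphi$ uses the closability argument of \cite{BG23}. The theorem still holds if we add to $b$ a field with symmetric derivative in $L^2$ (Remark \ref{remsym}). We do not address two refinements known in $\RR^n$, namely singular divergence (\cite{BB20}, see also \cite{ABRV26}) and special fields of bounded deformation (\cite{ACM05}).

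The resolvents are studied in Section \ref{secres}, and the computation above is made rigorous in Lemma \ref{mainlemma}.

\section{Preliminaries}\label{secprel}
Throughout, $(\XX,\dist,\mass)$ is an $\RCD(K,\infty)$ space (\cite{AGS14,AGMR15}) and we use the calculus of \cite{Gig18}. Bounded sets have finite measure. We write $\|\cdot\|_p$ for the norm of $L^p(\mass)$ and $\LIP_{bs}(\XX)$ for the Lipschitz functions with bounded support. Set
$$\cS\defeq\{f\in D(\Delta):f,|\nabla f|,\Delta f\in L^\infty(\mass)\},\qquad\TestF(\XX)\defeq\{f\in\cS:\Delta f\in W^{1,2}(\XX)\}.$$
The space $\cS$ is an algebra, and we identify its elements with their Lipschitz representatives.

We need the following facts from \cite{AGS14,Sav14,Gig18}. The heat flow satisfies $\|\nabla P_tF\|_\infty\le e^{|K|t}(2t)^{-1/2}\|F\|_\infty$. Integrating in time we get
\begin{equation}\label{gradres}
\|\nabla(1-\tau\Delta)^{-1}F\|_\infty\le2\tau^{-1/2}\|F\|_\infty\qquad\text{for $F\in L^2\cap L^\infty(\mass)$, $\tau>0$, $|K|\tau\le1/2$}.
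\end{equation}
If $f\in D(\Delta)$, then $|\nabla f|\in W^{1,2}(\XX)$ and
\begin{equation}\label{hessbound}
\|\nabla|\nabla f|\|_2\le\||\Hess f|_\HS\|_2\le C_K(\|f\|_2+\|\Delta f\|_2).
\end{equation}
If $f,g\in\cS$, then $\nabla f\cdot\nabla g\in W^{1,2}(\XX)$, with gradient $\Hess f\,\nabla g+\Hess g\,\nabla f$. Finally, for $e,H\in\TestF(\XX)$ we have, in duality with $W^{1,2}(\XX)$,
\begin{align}
\Delta|\nabla e|^2&\ge2\nabla e\cdot\nabla\Delta e+2K|\nabla e|^2,\label{bochner}\\
\Delta(\nabla H\cdot\nabla e)&=\nabla H\cdot\nabla\Delta e+2\dive(\Hess H\,\nabla e)-\nabla\Delta H\cdot\nabla e.\label{hessid}
\end{align}
The first is Bochner's inequality. To obtain the second, integrate over $\XX$ the identity
$$2\Hess H(\nabla e,\nabla\psi)=\nabla e\cdot\nabla(\nabla H\cdot\nabla\psi)+\nabla\psi\cdot\nabla(\nabla H\cdot\nabla e)-\nabla H\cdot\nabla(\nabla e\cdot\nabla\psi),$$
for $\psi\in\TestF(\XX)$, and integrate by parts.

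By separability and resolvent approximation, we can fix a countable $\mathbb Q$-vector space $\cD\subseteq\TestF(\XX)$ with two properties: it is dense in $D(\Delta)$ for the graph norm, and every function in $W^{1,2}\cap L^\infty$ is the $W^{1,2}$-limit of a uniformly bounded sequence in $\cD$.
\medskip

Let $\mu\ll\capa$ be a finite Borel measure, where $\capa$ is the $2$-capacity. Sobolev functions are defined $\mu$-a.e.\ through their quasi-continuous representatives. Inequalities between them which hold $\mass$-a.e.\ also hold $\mu$-a.e., and convergence in $W^{1,2}(\XX)$ implies convergence in $\mu$-measure.

We describe the tangent module over $\mu$ (\cite{DGP21,BPS23}) by its fibres. For $\mu$-a.e.\ $x$, the form $(H,H')\mapsto\nabla H\cdot\nabla H'(x)$ on $\cD$ is bilinear and non-negative. By quotient and completion it defines a Hilbert space $T_x$, in which the vectors $\nabla H(x)$, $H\in\cD$, are dense. By \eqref{hessbound} and approximation, $\nabla f(x)\in T_x$ is defined $\mu$-a.e.\ for every $f\in\cS$, and scalar products of such gradients agree with their quasi-continuous representatives. For linear maps, $|\cdot|$ is the operator norm and $|\cdot|_\HS$ the Hilbert--Schmidt norm.

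For $b\in L^2(T\XX)$ and $g,f_1,f_2\in\cS$ set
$$\cN_b(g;f_1,f_2)\defeq-\int_\XX\big((b\cdot\nabla f_2)\dive(g\nabla f_1)+g\Hess f_2(b,\nabla f_1)\big)\dd\mass.$$
This is the weak form of $\int g\,\nabla_{\nabla f_1}b\cdot\nabla f_2\dd\mass$, which defines the covariant derivative in \cite{Gig18}.

\begin{defn}
A field $b\in L^2(T\XX)$ belongs to $\BV(T\XX)$ if there are a finite measure $\mu\ll\capa$ and a measurable field of operators $\nu(x):T_x\to T_x$, with $|\nu|_\HS=1$ $\mu$-a.e., such that
\begin{equation}\label{defbv}
\cN_b(g;f_1,f_2)=\int_\XX g\;\nu\nabla f_1\cdot\nabla f_2\dd\mu\qquad\text{for all }g,f_1,f_2\in\TestF(\XX).
\end{equation}
We write $\nabla b=\nu\mu$ and $\|b\|_\BV\defeq\|b\|_2+\mu(\XX)$.
\end{defn}

By heat flow approximation and \eqref{hessbound}, formula \eqref{defbv} extends to $g,f_1,f_2\in\cS$ and to $g\in\LIP_{bs}(\XX)$. By cut-off it extends to $g=1$.

Examples are the finite sums $\sum_if_iv_i$, with $f_i\in\BV(\XX)\cap L^\infty(\mass)$ and $v_i$ test vector fields. Indeed $|\DD f_i|\ll\capa$, and the integration by parts formula for $\BV$ functions holds on $\RCD(K,\infty)$ spaces (\cite{BG22}). A singular derivative is compatible with an integrable divergence. For $H_0,H_1,H_2\in\TestF(\XX)$ the field $W\defeq(\nabla H_0\cdot\nabla H_1)\nabla H_2-(\nabla H_0\cdot\nabla H_2)\nabla H_1$ is orthogonal to $\nabla H_0$. Thus, for a.e.\ $s$, the shear $1_{\{H_0>s\}}W$ is locally $\BV$ and has divergence $1_{\{H_0>s\}}\dive W$.
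\medskip

Let $I$ be a bounded open interval. A function on $I\times\XX$ is \emph{locally integrable} if it is integrable on $I\times B$ for every bounded $B$. For a Borel family $b=(b_t)_{t\in I}$ of vector fields, we write $b\in L^1(I;\BV_{loc}(T\XX))$ if, for every $\chi\in\LIP_{bs}(\XX)$, we have $\chi b_t\in\BV(T\XX)$ for a.e.\ $t$ and $\|\chi b_t\|_\BV$ is bounded by an integrable function of $t$.

Let $\dive b$ and $g$ be locally integrable and let $u\in L^\infty(I\times\XX)$. We say that $\DD_bu=g$ if, for every $\phi\in\LIP_{bs}(\XX)$,
\begin{equation}\label{defD}
\frac{\mathrm d}{\mathrm dt}\int_\XX\phi u\dd\mass=\int_\XX\big(u\,b\cdot\nabla\phi+\phi(g+u\dive b)\big)\dd\mass
\end{equation}
in the sense of distributions in $I$. For vector valued $u$ this is understood componentwise.
\medskip

The last step of our proof uses the following form of \cite[Theorem 1.1]{AM16} and \cite[Theorem 1.1]{ABM25}, see also \cite[Theorem 1]{BG23}.

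\begin{thm}\label{AMthm}
Let $\varpi$ be a finite measure on $\RR^m$. There is a Borel family of subspaces $\cV(y)\subseteq\RR^m$ with these properties.
\begin{enumerate}[label=\roman*)]
\item Every $\varphi\in\LIP(\RR^m)$ has a differential $\nabla_\cV\varphi(y)$ along $\cV(y)$ at $\varpi$-a.e.\ $y$.
\item Let $\tau\in L^\infty(\varpi)^m$. Assume that $\nabla\varphi_k\cdot\tau$ converges weakly$^*$ in $L^\infty(\varpi)$ whenever $\varphi_k\in C^1(\RR^m)$ are equi-bounded, equi-Lipschitz and converge pointwise to some $\varphi$. Then $\tau\in\cV$ $\varpi$-a.e., and the limit is $\nabla_\cV\varphi\cdot\tau$.
\end{enumerate}
\end{thm}

\section{Resolvents with drift}\label{secres}
Our objects depend on a small parameter $r>0$, which we often omit from the notation. Set
$$\|f\|_{(r)}\defeq\|f\|_\infty+r\|\nabla f\|_\infty+r^2\|\Delta f\|_\infty.$$
A family $(f_r)\subseteq\cS$ is \emph{tame} if $\|f_r\|_2+\|f_r\|_{(r)}$ is bounded as $r\to0$. A family $(e_r)\subseteq W^{1,2}(\XX)$ is \emph{negligible} if
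$$\|e_r\|_2+r\|\nabla e_r\|_2=O(r).$$
We write $f_r\simeq g_r$ if $f_r-g_r$ is negligible. The next lemma is the only link between $\mass$ and singular measures that we need.

\begin{lem}\label{negl}
Let $\mu\ll\capa$ be finite. Then negligible families converge to $0$ in $\mu$-measure.
\end{lem}
\begin{proof}
The functions $a_r\defeq|e_r|\wedge1$ are bounded in $W^{1,2}(\XX)$ and tend to $0$ in $L^2(\mass)$, hence weakly in $W^{1,2}(\XX)$. Suppose that $\int a_{r_j}\dd\mu\ge\eta>0$ along a sequence $r_j\to0$. By Mazur's lemma, suitable convex combinations of the $a_{r_j}$ tend to $0$ strongly in $W^{1,2}(\XX)$, hence in $\mu$-measure. They take values in $[0,1]$ and their integrals are at least $\eta$, a contradiction.
\end{proof}

Given $\delta>0$ and $v=\nabla H$ with $H\in\TestF(\XX)$, define
$$\TT_vf\defeq v\cdot\nabla f+\tfrac12f\Delta H,\qquad L\defeq\delta r^2\Delta+r\TT_v,\qquad S\defeq(1-L)^{-1}.$$
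The operator $\TT_v$ is skew-symmetric on $W^{1,2}(\XX)$. So $S:L^2(\mass)\to D(\Delta)$ is well defined by the Lax--Milgram theorem, and $S^*$ is obtained by changing $v$ into $-v$.

In the next two lemmas $r$ is small. The threshold on $r$ and the constants $C$ depend on $\delta$ and $H$. They are uniform when $H$ varies in a bounded subset of a finite dimensional subspace of $\TestF(\XX)$.

\begin{lem}\label{res}
The operator $S$ has the following properties.
\begin{enumerate}[label=\roman*)]
\item Let $e\in W^{1,2}(\XX)$. If $(1-L)e\le0$ weakly, then $e\le0$. If $(1-L)e=F+r\dive W$, then
$$\|e\|_2+r\|\nabla e\|_2\le C(\|F\|_2+\|W\|_2).$$
In particular $S$ preserves order, and $SF_r$ is negligible whenever $\|F_r\|_2=O(r)$.
\item If $F\in L^2\cap L^\infty(\mass)$, then $SF\in\cS$, $\|SF\|_\infty\le(1+Cr)\|F\|_\infty$ and $\|SF\|_{(r)}\le C\|F\|_\infty$.
\item If $F_r\to F$ in $L^2(\mass)$, then $SF_r\to F$ and $r|\nabla SF_r|\to0$ in $L^2(\mass)$.
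\item If $\phi\in\cS$ and $F\in L^2\cap L^\infty(\mass)$, then $\|S(\phi F)-\phi SF\|_{(r)}\le C_\phi\,r\|F\|_\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
For item $i)$, test the equation with $e^+$ and with $e$ respectively. The drift term vanishes by skew-symmetry.

For item $ii)$, let $e\defeq SF$ and $a\defeq(1-\frac r2\|\Delta H\|_\infty)^{-1}\|F\|_\infty$. Testing with $(e-a)^+$ gives
$$\int_\XX|(e-a)^+|^2\dd\mass\le\int_\XX\big(F-a+\tfrac{ra}2\Delta H\big)(e-a)^+\dd\mass\le0.$$
The same applies to $-e$, so $|e|\le a$. Next, for every $\lambda>0$ the function $e$ is a fixed point of
$$\tilde e\mapsto(\lambda-\delta r^2\Delta)^{-1}\big(F+(\lambda-1)e+r\TT_v\tilde e\big).$$
For $p=2$ and for $p=\infty$, this map is Lipschitz for the norm $\|\cdot\|_p+r\|\nabla\cdot\|_p$, with constant at most $C(\lambda^{-1}+\lambda^{-1/2})$. This follows from the spectral theorem and from \eqref{gradres}. Fix $\lambda$, independent of $r$, so that both constants are at most $1/2$. Then the iterates of $0$ converge to $e$ in both norms, and $r\|\nabla e\|_\infty\le C\|F\|_\infty$. The bound on $r^2\Delta e$ follows from the equation.

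By item $i)$ and density, it suffices to prove item $iii)$ for $F_r=F\in W^{1,2}(\XX)$. In this case $(1-L)(SF-F)=r\TT_vF+r\dive(\delta r\nabla F)$, so $SF\simeq F$.

Item $iv)$ follows from item $ii)$ and the identity
$$S(\phi F)-\phi e=S\big(\delta r^2(2\nabla\phi\cdot\nabla e+e\Delta\phi)+re\,v\cdot\nabla\phi\big),\qquad e=SF.\qedhere$$
\end{proof}

The Lipschitz bound in item $ii)$ deteriorates when $v$ is large or $\delta$ is small. Up to negligible errors, however, $S$ behaves like a convolution with a probability measure.

\begin{lem}\label{comm}
Let $(F_r)$ be tame. Then $(SF_r)$ is tame and
\begin{enumerate}[label=\roman*)]
\item $r\,w\cdot\nabla SF_r\simeq S(r\,w\cdot\nabla F_r)\simeq S(r\TT_wF_r)$ for every $w=\nabla H'$ with $H'\in\TestF(\XX)$,
\item $r^2|\nabla SF_r|^2\le S(r^2|\nabla F_r|^2)+n_r$ for a negligible family $(n_r)$.
\end{enumerate}
\end{lem}
\begin{proof}
The family $e\defeq SF$ is tame by Lemma \ref{res}. The right hand side of
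\begin{equation}\label{eqe}
\delta r^2\Delta e=e-F-r\TT_ve
\end{equation}
belongs to $W^{1,2}(\XX)$, so $e\in\TestF(\XX)$.

We differentiate \eqref{eqe} along $w$ and use \eqref{hessid}. This gives
$$(1-L)(r\,w\cdot\nabla e)=r\,w\cdot\nabla F+G+r\dive W,$$
where
\begin{align*}
G&=\delta r^3\nabla\Delta H'\cdot\nabla e+r^2(\Hess H\,w-\Hess H'\,v)\cdot\nabla e+\tfrac12r^2e\,w\cdot\nabla\Delta H,\\
W&=-2\delta r^2\Hess H'\,\nabla e.
\end{align*}
Since $e$ and $r|\nabla e|$ are uniformly bounded, $\|G\|_2+\|W\|_2=O(r)$. Lemma \ref{res} $i)$ gives the first relation in item $i)$. It also gives the second, because $\|rF\Delta H'\|_2=O(r)$.

For item $ii)$ let $q\defeq r^2|\nabla e|^2$, which is bounded in $L^1\cap L^\infty(\mass)$. Inserting \eqref{eqe} in \eqref{bochner} we find
$$(1-L)q\le2r^2\nabla e\cdot\nabla F-q+G'\le r^2|\nabla F|^2+G',$$
where
$$G'=2r^3\Hess H(\nabla e,\nabla e)+r^3e\,\nabla\Delta H\cdot\nabla e+\big(\tfrac r2\Delta H-2K\delta r^2\big)q.$$
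As $\|G'\|_2=O(r)$, Lemma \ref{res} $i)$ gives the claim with $n_r\defeq SG'$.
\end{proof}

\section{Technical results}
Let $b\in L^2(T\XX)$ with $\dive b\in L^1(\mass)$. By density, $\int b\cdot\nabla\phi\dd\mass=-\int\phi\dive b\dd\mass$ for every $\phi\in W^{1,2}\cap L^\infty$. If $L$ is a linear combination of $\Delta$ and $\TT_v$, we define its commutator with $b$ by
$$\cC_L(f,g)\defeq-\int_\XX\big((L^*g)\,b\cdot\nabla f+(Lf)\,b\cdot\nabla g\big)\dd\mass\qquad\text{for }f,g\in\cS.$$
Notice that $\cC_{\TT_v}$ is antisymmetric.

\begin{lem}\label{commb}
Let $b$ be as above, $f,g\in\cS$ and $v=\nabla H$ with $H\in\TestF(\XX)$. Then
\begin{gather}
\cC_\Delta(f,g)=\cN_b(1;f,g)+\cN_b(1;g,f)-\int_\XX\nabla f\cdot\nabla g\,\dive b\dd\mass,\label{cdelta}\\
\big|\cC_{\TT_v}(f,g)+\cN_b(g;H,f)\big|\le\int_\XX Y\big(|g||\nabla f|+|f||\nabla g|\big)\dd\mass,\label{cdrift}
\end{gather}
where $Y\defeq|v||\dive b|+|b|(|\Delta H|+|\Hess H|)\in L^1(\mass)$.
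\end{lem}
\begin{proof}
The two Hessian terms in $\cN_b(1;f,g)+\cN_b(1;g,f)$ add up to $-\int b\cdot\nabla(\nabla f\cdot\nabla g)\dd\mass$, which gives \eqref{cdelta}.

For \eqref{cdrift}, insert $\Hess f(b,v)=b\cdot\nabla(v\cdot\nabla f)-\Hess H(b,\nabla f)$ in the definition of $\cN_b(g;H,f)$ and integrate the first term by parts. We obtain
$$\cC_{\TT_v}(f,g)+\cN_b(g;H,f)=\int_\XX\Big(g\,(v\cdot\nabla f)\dive b+g\Hess H(b,\nabla f)-\tfrac12\Delta H\;b\cdot\nabla(fg)\Big)\dd\mass.\qedhere$$
\end{proof}

The construction in the next lemma is due to Alberti, see \cite{DeL07}. Starting from a Gaussian, as in \cite{Tre15}, makes the bounds independent of $k$. For $\rho\in W^{1,1}(\RR^k)$ we set $\Lambda(\rho)\defeq\sup_{|z|=1}\|\partial_z\rho\|_{L^1(\RR^k)}$.

\begin{lem}\label{alberti}
Let $M$ be a $k\times k$ matrix with $|M|\le2$ and let $\ell>0$. There is a probability density $\rho\in C_c^\infty(\RR^k)$ such that
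$$\int_{\RR^k}|\dive(\rho Mh)|\dd h\le\frac3\ell,\qquad\Lambda(\rho)\le2e^{2\ell},\qquad\int_{\RR^k}|Bh|\,\rho(h)\dd h\le2e^{2\ell}|B|_\HS,$$
the last one for every linear map $B$ from $\RR^k$ to a Hilbert space.
\end{lem}
\begin{proof}
Let $\gamma_s$ be the density of the image of the standard Gaussian measure under $e^{sM}$, and let $\bar\gamma\defeq\frac1\ell\int_0^\ell\gamma_s\dd s$. As $\partial_s\gamma_s+\dive(\gamma_sMh)=0$, we have $\dive(\bar\gamma Mh)=(\gamma_0-\gamma_\ell)/\ell$, whose $L^1$ norm is at most $2/\ell$. By the Cauchy--Schwarz inequality, for $0\le s\le\ell$,
$$\|\partial_z\gamma_s\|_{L^1}\le|e^{-sM}z|\le e^{2\ell}|z|,\qquad\int_{\RR^k}|Bh|\gamma_s\dd h\le|Be^{sM}|_\HS\le e^{2\ell}|B|_\HS.$$
It remains to multiply $\bar\gamma$ by $\chi(h/j)$, with $\chi$ a standard cut-off function and $j$ large, and to normalize.
\end{proof}

\section{Main result}
We now define the regularization. It depends on the following \emph{data}: functions $H_1,\dots,H_k\in\TestF(\XX)$, a probability density $\rho\in C_c^\infty(\RR^k)$, and numbers $\epsilon,\delta>0$. For $h\in\RR^k$ let $v_h\defeq\sum_ih_i\nabla H_i$ and
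$$J\defeq(1-\epsilon r^2\Delta)^{-1},\qquad S_h\defeq(1-\delta r^2\Delta-r\TT_{v_h})^{-1},\qquad R\defeq\int_{\RR^k}JS_h^2J\,\rho(h)\dd h.$$
The results of Section \ref{secres} apply to $J$, and to $S_h$ uniformly for $h$ in the support of $\rho$. The resolvent identity and Lemma \ref{res} show that, for fixed $r$ and $F\in L^2\cap L^\infty(\mass)$, the map $h\mapsto S_hF$ is $C^1$ for the norm $\|\cdot\|_{D(\Delta)}+\|\cdot\|_{(r)}$. Its derivative in direction $z\in\RR^k$ is
\begin{equation}\label{derh}
\partial_zS_hF=S_h(r\TT_{v_z}S_hF).
\end{equation}
The quantity to be estimated is
$$\cE_r(f,g)\defeq\int_\XX\big(g\,b\cdot\nabla Rf+f\,b\cdot\nabla R^*g+fg\dive b\big)\dd\mass.$$

\begin{lem}\label{mainlemma}
Let $b\in\BV(T\XX)$, with $\nabla b=\nu\mu$ and $\dive b\in L^1(\mass)$. Fix the data, a $k\times k$ matrix $M$ and $\phi\in\cS$. Let $V(x):\RR^k\to T_x$ be the map $h\mapsto v_h(x)$, and set
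\begin{equation}\label{theta}
\begin{split}
\theta\defeq{}&\int_{\RR^k}|\dive(\rho Mh)|\dd h+\frac1{\sqrt\epsilon}\int_{\RR^k}|(\nu V-VM)h|\,\rho(h)\dd h\\
&+\frac\delta\epsilon+|\nu-VMV^t|+\sqrt\epsilon\,\Lambda(\rho)|V||M|.
\end{split}
\end{equation}
Then, for all $f,g\in L^2(\mass)$ with $|f|,|g|\le1$,
\begin{align}
|\cE_r(f,\phi g)|&\le C\big(\|b\|_\BV+\|\dive b\|_1\big)\qquad\text{for }r<r_0,\label{crude}\\
\limsup_{r\to0}|\cE_r(f,\phi g)|&\le c\int_\XX|\phi|\,\theta\dd\mu.\label{sharp}
\end{align}
Here $C$ and $r_0$ do not depend on $b,f,g$, and $c$ is a numerical constant.
\end{lem}
\begin{proof}
\textsc{Step 1: expansion of the commutator.} For $h$ in the support of $\rho$, set $f_{-1}\defeq f$ and
$$f_0\defeq Jf,\qquad f_1\defeq S_hf_0,\qquad f_2\defeq S_hf_1,\qquad f_3\defeq Jf_2.$$
Define $g_{-1},\dots,g_3$ in the same way, starting from $\phi g$ and with $S_{-h}$ in place of $S_h$. Thus $Rf=\int f_3\rho\dd h$ and $R^*(\phi g)=\int g_3\rho\dd h$. By Lemma \ref{res}, for $0\le j\le3$ the families $f_j,g_j$ are tame and, as $r\to0$,
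\begin{equation}\label{l2conv}
f_j\to f,\qquad g_j\to\phi g,\qquad r|\nabla f_j|+r|\nabla g_j|\to0\qquad\text{in }L^2(\mass).
\end{equation}

Let $L_0=L_3\defeq\epsilon r^2\Delta$ and $L_1=L_2\defeq\delta r^2\Delta+r\TT_{v_h}$. Then $f_{j-1}=(1-L_j)f_j$ and $g_{2-j}=(1-L_j^*)g_{3-j}$, so
$$\int_\XX\big(g_{2-j}\,b\cdot\nabla f_j+f_{j-1}\,b\cdot\nabla g_{3-j}\big)\dd\mass=\cC_{L_j}(f_j,g_{3-j})-\int_\XX f_jg_{3-j}\dive b\dd\mass.$$
We sum over $j=0,\dots,3$. The intermediate terms on the left pair up into $b\cdot\nabla(f_jg_{2-j})$, $j=0,1,2$. Hence $\cE_r(f,\phi g)$ is the integral against $\rho(h)\dd h$ of
$$\sum_{j=0}^3\cC_{L_j}(f_j,g_{3-j})+\int_\XX\Big(f\phi g+\sum_{j=0}^2f_jg_{2-j}-\sum_{j=0}^3f_jg_{3-j}\Big)\dive b\dd\mass.$$

We apply Lemma \ref{commb} and \eqref{defbv}, using the antisymmetry of $\cC_{\TT_{v_h}}$ for $j=2$. Write $\nabla_r\defeq r\nabla$ and $\nu'\defeq\nu+\nu^t$. We obtain
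\begin{equation}\label{expansion}
\cE_r(f,\phi g)=\int_{\RR^k}\int_\XX(Q_1+Q_2+Q_3)\dd\mu\;\rho(h)\dd h+\omega_r,
\end{equation}
where
\begin{align*}
Q_1&\defeq\delta\,\big(\nu'\nabla_rf_2\cdot\nabla_rg_1+\nu'\nabla_rf_1\cdot\nabla_rg_2\big),\\
Q_2&\defeq-g_1\,\nu v_h\cdot\nabla_rf_2+f_1\,\nu v_h\cdot\nabla_rg_2,\\
Q_3&\defeq\epsilon\,\big(\nu'\nabla_rf_3\cdot\nabla_rg_0+\nu'\nabla_rf_0\cdot\nabla_rg_3\big),
\end{align*}
and $\omega_r$ collects the integrals with respect to $\mass$. Each of these is bounded by the integral of $|\dive b|$ or $Y$ times a uniformly bounded function, which tends to $0$ in $\mass$-measure by \eqref{l2conv}. Therefore $|\omega_r|\le C(\|b\|_2+\|\dive b\|_1)$ and $\omega_r\to0$. The $Q_i$ are uniformly bounded, so \eqref{crude} follows.

By Lemma \ref{res} $ii)$ and $iv)$, $g_j$ equals $\phi$ times the corresponding function built from $g$, up to an error $O(r)$ in $\|\cdot\|_{(r)}$. Also $\nabla_r\phi=O(r)$ uniformly. \emph{From now on $g_j$ and $Q_i$ are built from $g$ instead of $\phi g$}, and \eqref{expansion} becomes
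\begin{equation}\label{expansion2}
\cE_r(f,\phi g)=\int_\XX\phi\int_{\RR^k}(Q_1+Q_2+Q_3)\,\rho(h)\dd h\dd\mu+o(1).
\end{equation}

\textsc{Step 2: bounds with numerical constants.} We write $a_r\lesssim\vartheta$ if $(|a_r|-c\vartheta)^+\to0$ in $\mu$-measure for a numerical constant $c$. All the quantities below are bounded uniformly in $r$, $x$ and $h$. By dominated convergence, such relations can thus be integrated in $h$ and in $x$.

For small $r$ we have $|f_j|,|g_j|\le2$. We claim that
\begin{equation}\label{gradsharp}
\nabla_rf_j\lesssim\epsilon^{-1/2},\qquad\nabla_rg_j\lesssim\epsilon^{-1/2}\qquad\text{for }0\le j\le3.
\end{equation}
For $j=0,3$ this is \eqref{gradres}. For $j=1,2$, Lemma \ref{comm} $ii)$ and Lemma \ref{res} give, for small $r$,
$$|\nabla_rf_j|^2\le S_h^j(|\nabla_rf_0|^2)+n_r\le8/\epsilon+n_r$$
with $n_r$ negligible, and we conclude by Lemma \ref{negl}. The same argument applies to $g_j$. As $|\nu'|\le2$, a first consequence is
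\begin{equation}\label{q1}
\int_{\RR^k}Q_1\,\rho\dd h\lesssim\frac\delta\epsilon.
\end{equation}

\textsc{Step 3: the drift term.} The functions $f_0,g_0$ do not depend on $h$. By \eqref{derh} and Lemma \ref{comm} $i)$, for every $z\in\RR^k$,
\begin{equation}\label{key}
v_z\cdot\nabla_rf_2\simeq\partial_zf_1,\qquad v_z\cdot\nabla_rg_2\simeq-\partial_zg_1.
\end{equation}
In $Q_2$ we write $\nu v_h=v_{Mh}+(\nu V-VM)h$. To the first summand we apply \eqref{key} with $z=Mh$ and Lemma \ref{negl}. To the second we apply \eqref{gradsharp}. We get
$$Q_2+Mh\cdot\nabla_h(f_1g_1)\lesssim\epsilon^{-1/2}|(\nu V-VM)h|.$$
Since $|f_1g_1|\le4$, integration by parts in $h$ gives
\begin{equation}\label{q2}
\int_{\RR^k}Q_2\,\rho\dd h\lesssim\int_{\RR^k}|\dive(\rho Mh)|\dd h+\frac1{\sqrt\epsilon}\int_{\RR^k}|(\nu V-VM)h|\,\rho\dd h.
\end{equation}

\textsc{Step 4: the outer resolvents.} Let $\xi\defeq\int\nabla_rf_3\,\rho\dd h$, so that $\xi\lesssim\epsilon^{-1/2}$. In the directions $v_z$ we have a bound which does not depend on $\epsilon$. Indeed, by Lemma \ref{comm} $i)$ applied to $J$, and by \eqref{key},
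$$v_z\cdot\nabla_rf_3\simeq J(v_z\cdot\nabla_rf_2)\simeq\partial_z(Jf_1).$$
We use this for the vectors $z$ of a basis of $\RR^k$ and integrate by parts in $h$. By Lemma \ref{negl},
$$V^t\xi+\zeta\to0\quad\text{in $\mu$-measure},\qquad\text{where }\zeta\defeq\int_{\RR^k}Jf_1\;\nabla\rho(h)\dd h.$$
At every point, $|\zeta\cdot z|\le2\Lambda(\rho)|z|$ for all $z$. Hence $V^t\xi\lesssim\Lambda(\rho)$. Comparing $\nu'$ with $V(M+M^t)V^t$ we deduce
$$\nu'\xi\lesssim\epsilon^{-1/2}|\nu-VMV^t|+\Lambda(\rho)|V||M|.$$
The same holds with $g_3$ in place of $f_3$. As $\nabla_rf_0$ and $\nabla_rg_0$ do not depend on $h$ and satisfy \eqref{gradsharp},
\begin{equation}\label{q3}
\int_{\RR^k}Q_3\,\rho\dd h\lesssim|\nu-VMV^t|+\sqrt\epsilon\,\Lambda(\rho)|V||M|.
\end{equation}
Inserting \eqref{q1}, \eqref{q2} and \eqref{q3} in \eqref{expansion2} we obtain \eqref{sharp}.
\end{proof}

We will use only a countable family $\Pi$ of choices of the data and of $M$, which does not depend on $b$. We take $k,\ell\in\mathbb N$, functions $H_i\in\cD$, rational $\epsilon,\delta>0$, a rational matrix $M$ with $|M|\le2$, and the density $\rho$ given by Lemma \ref{alberti}. For $\pi\in\Pi$ we call $\theta_\pi$ the function in \eqref{theta}. It is bounded.

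\begin{lem}\label{inftheta}
If $b\in\BV(T\XX)$ and $\nabla b=\nu\mu$, then $\inf_{\pi\in\Pi}\theta_\pi=0$ $\mu$-a.e.
\end{lem}
\begin{proof}
Fix a point $x$ at which $T_x$ and $\nu$ are defined, and let $\kappa>0$. Since $\nu$ is Hilbert--Schmidt, there is a linear isometric embedding $V_0:\RR^k\to T_x$ such that $|\nu-V_0M_0V_0^t|_\HS<\kappa$, where $M_0\defeq V_0^t\nu V_0$. Multiplying on the right by $V_0$ we also get $|\nu V_0-V_0M_0|_\HS<\kappa$. By density we can choose $H_1,\dots,H_k\in\cD$ and a rational matrix $M$ such that, at $x$,
$$|V|,|M|\le2,\qquad|\nu-VMV^t|_\HS<\kappa,\qquad|\nu V-VM|_\HS<\kappa.$$
Lemma \ref{alberti} then gives
$$\theta_\pi(x)\le\frac3\ell+\frac{2e^{2\ell}\kappa}{\sqrt\epsilon}+\frac\delta\epsilon+\kappa+8e^{2\ell}\sqrt\epsilon.$$
The right hand side does not depend on $k$. To make it small we choose first $\ell$, then $\epsilon$, and finally $\delta$ and $\kappa$.
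\end{proof}

\begin{thm}\label{mainthm}
Let $(\XX,\dist,\mass)$ be an $\RCD(K,\infty)$ space and let $b\in L^1(I;\BV_{loc}(T\XX))$ have locally integrable divergence. Let $u\in L^\infty(I\times\XX)^m$ be such that $\DD_bu$ is locally integrable, and let $\varphi\in\LIP(\RR^m)$. Then, for a.e.\ $(t,x)$, $\varphi$ is differentiable at $u(t,x)$ in direction $\DD_bu(t,x)$, and
\begin{equation}\label{chain}
\DD_b(\varphi\circ u)=\partial_{\DD_bu}\varphi(u).
\end{equation}
\end{thm}
\begin{proof}
\textsc{Step 1: the Leibniz rule.} Let $u,w$ be scalar, with $|u|,|w|\le1$ and $\DD_bu,\DD_bw$ locally integrable. We claim that
\begin{equation}\label{leibniz}
\DD_b(uw)=u\,\DD_bw+w\,\DD_bu.
\end{equation}
The claim is local. We multiply $u,w$ by a Lipschitz cut-off function, and $b$ by a larger one. So we can assume that $u,w,b$ vanish outside a bounded subset of $\XX$, that $\|b_t\|_\BV+\|\dive b_t\|_1$ is bounded by an integrable function, and that
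$$G_u\defeq\DD_bu+u\dive b,\qquad G_w\defeq\DD_bw+w\dive b$$
belong to $L^1(I\times\XX)$. By density, \eqref{defD} then holds for test functions in $W^{1,2}\cap L^\infty$. For $\phi\in\cD$ it also holds for $\phi w$, with $G_{\phi w}=\phi G_w+w\,b\cdot\nabla\phi$. Consider the distribution on $I$
$$\sigma^\phi\defeq\frac{\mathrm d}{\mathrm dt}\int_\XX\phi uw\dd\mass-\int_\XX\big(uG_{\phi w}+\phi wG_u-\phi uw\dive b\big)\dd\mass.$$
It is linear in $\phi$. By the choice of $\cD$, \eqref{leibniz} follows if $\sigma^\phi=0$ for every $\phi\in\cD$.

Fix $\pi\in\Pi$. For fixed small $r$, the operators $R$ and $R^*$ are bounded from $L^2(\mass)$ to $W^{1,2}(\XX)$ and bounded for the $L^\infty$ norm. Therefore
$$\frac{\mathrm d}{\mathrm dt}\int_\XX\phi w\,Ru\dd\mass=\cE_r(u_t,\phi w_t)+\int_\XX\big(G_{\phi w}\,Ru+G_u\,R^*(\phi w)-\phi uw\dive b\big)\dd\mass,$$
where $\cE_r$ is computed with $b_t$. To justify this, mollify in time the equations for $u$ and $\phi w$, apply the product rule and remove the mollification. This is possible because $ub,\phi wb\in L^1(I;L^2(T\XX))$ and $G_u,G_{\phi w}\in L^1(I\times\XX)$.

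Let $r\to0$ along a sequence. By Lemma \ref{res} $ii)$ and $iii)$, $\cE_r(u_t,\phi w_t)\to\sigma^\phi$ in the sense of distributions. By \eqref{crude} this sequence is dominated in $L^1(I)$. Hence $\sigma^\phi\in L^1(I)$. Fatou's lemma on subintervals and Lebesgue differentiation give $|\sigma^\phi(t)|\le\limsup_r|\cE_r(u_t,\phi w_t)|$ for a.e.\ $t$.

Write $\nabla b_t=\nu_t\mu_t$. As $\cD$ and $\Pi$ are countable, \eqref{sharp} shows that for a.e.\ $t$ the map $\phi\mapsto\sigma^\phi(t)$ is $\mathbb Q$-linear and
$$|\sigma^\phi(t)|\le c\int_\XX|\phi|\,\theta_\pi\dd\mu_t\qquad\text{for all $\phi\in\cD$ and $\pi\in\Pi$},$$
with $\theta_\pi$ computed from $\nu_t$. Fix such a $t$. Since $\mu_t\ll\capa$, the closure of $\cD$ in $L^1(\mu_t)$ contains $\LIP_{bs}(\XX)$, so $\cD$ is dense in $L^1(\mu_t)$. Thus $\sigma^\phi(t)=\int\phi s\dd\mu_t$ for a unique $s\in L^\infty(\mu_t)$, and $|s|\le c\,\theta_\pi$ $\mu_t$-a.e.\ for every $\pi$. By Lemma \ref{inftheta}, $s=0$. This proves \eqref{leibniz}.

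\textsc{Step 2: smooth $\varphi$.} We return to vector valued $u$. By \eqref{leibniz}, formula \eqref{chain} holds for polynomials. By approximation on a ball containing the range of $u$, it holds for every $\varphi\in C^1(\RR^m)$.

\textsc{Step 3: Lipschitz $\varphi$.} We argue as in \cite{BG23}. There the inner map is made injective with a chart, which we do not have, so we use conditional expectations instead.

We can assume that $\varphi$ is bounded. Let $\varphi_k\in C^1(\RR^m)$ be equi-bounded, equi-Lipschitz and converge pointwise to $\varphi$. The functions $\nabla\varphi_k(u)\cdot\DD_bu$ are dominated by a multiple of $|\DD_bu|$. By Step 2 and \eqref{defD}, each of their weak limit points equals $\DD_b(\varphi\circ u)$. So the latter exists, it vanishes where $\DD_bu=0$, and
\begin{equation}\label{weakconv}
\nabla\varphi_k(u)\cdot\DD_bu\rightharpoonup\DD_b(\varphi\circ u)\qquad\text{in $L^1(I\times B)$, for every bounded $B$}.
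\end{equation}

Fix $B$. Let $\lambda$ be the finite measure $|\DD_bu|\dd t\dd\mass$ on $I\times B$, and let $a\defeq\DD_bu/|\DD_bu|$ and $\varpi\defeq u_*\lambda$. For $\chi\in L^\infty(\lambda)$ define $\tau_\chi\in L^\infty(\varpi)^m$ by $\tau_\chi\varpi=u_*(\chi a\lambda)$. Since \eqref{weakconv} holds for every $\varphi$ and every approximating sequence, $\tau_\chi$ satisfies the assumption of Theorem \ref{AMthm} $ii)$. Hence $\tau_\chi\in\cV$ $\varpi$-a.e.

Let $P(y)$ be the orthogonal projection onto $\cV(y)^\perp$. Choosing as $\chi$ the $i$-th component of $P(u)a$ we get
$$0=\int(P\tau_\chi)_i\dd\varpi=\int\chi^2\dd\lambda.$$
So $a\in\cV(u)$ $\lambda$-a.e., and the differentiability claim follows from Theorem \ref{AMthm} $i)$. Finally, by \eqref{weakconv} and Theorem \ref{AMthm} $ii)$, for every bounded Borel $\chi$,
$$\int_{I\times B}\chi\,\DD_b(\varphi\circ u)\dd t\dd\mass=\lim_k\int\nabla\varphi_k\cdot\tau_\chi\dd\varpi=\int\nabla_\cV\varphi\cdot\tau_\chi\dd\varpi=\int\chi\,\nabla_\cV\varphi(u)\cdot a\dd\lambda.$$
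This is \eqref{chain}.
\end{proof}

Recall from \cite{AT14} that a \emph{regular Lagrangian flow} of $b$ is a Borel map $\mathbf X:[0,T]\times\XX\to\XX$ with the following properties. First, $(\mathbf X_t)_*\mass\le C\mass$ for some $C$ and all $t$. Second, for $\mass$-a.e.\ $x$ the curve $t\mapsto\mathbf X_t(x)$ is continuous and starts from $x$. Third, for every test function $f$ and $\mass$-a.e.\ $x$, $\frac{\mathrm d}{\mathrm dt}f(\mathbf X_t(x))=(b_t\cdot\nabla f)(\mathbf X_t(x))$ in the sense of distributions.

\begin{cor}\label{flows}
Let $(\XX,\dist,\mass)$ be an $\RCD(K,\infty)$ space and let $b\in L^1((0,T);\BV_{loc}(T\XX))$ have locally integrable divergence.
\begin{enumerate}[label=\roman*)]
\item If $|b|\in L^1((0,T);L^1(\mass)+L^\infty(\mass))$, then $\partial_tu+\dive(ub)=0$ has at most one solution in $L^\infty((0,T);L^1\cap L^\infty(\mass))$ with a given initial datum.
\item If $|b|,\dive b\in L^1((0,T);L^2(\mass))$ and $(\dive b)^-\in L^1((0,T);L^\infty(\mass))$, then $b$ has a regular Lagrangian flow, unique up to an $\mass$-negligible set of initial points.
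\end{enumerate}
\end{cor}
\begin{proof}
Let $u$ be a solution with zero initial datum, and extend $u$ and $b$ by zero to $(-1,0)$. Then $\DD_bu=-u\dive b$ on $(-1,T)$. Theorem \ref{mainthm} gives $\DD_b|u|=-|u|\dive b$, so $|u|$ is a solution too. Take $\chi_j\in\LIP_{bs}(\XX)$ increasing to $1$, with $|\nabla\chi_j|\le1/j$. For a.e.\ $t$,
$$\int_\XX\chi_j|u_t|\dd\mass\le\frac1j\int_0^T\int_\XX|u||b|\dd\mass\dd s\to0.$$
This proves item $i)$.

Under the assumptions of item $ii)$, non-negative solutions in $L^\infty((0,T);L^1\cap L^\infty(\mass))$ exist for all non-negative data in $L^1\cap L^\infty(\mass)$, with a uniform bound on the growth of the $L^\infty$ norm. This is proved in \cite[Section 4]{AT14} and needs no differentiability of $b$. By \cite[Section 8]{AT14}, existence and uniqueness in this class imply existence and uniqueness of the flow.
\end{proof}

\begin{rem}\label{remsym}
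Theorem \ref{mainthm} and Corollary \ref{flows} also hold for $b=b'+b''$, where $b'$ is as in Theorem \ref{mainthm} and $b''$ only has a symmetric derivative $E$ in $L^2$, as in \cite{BS20}. By this we mean that $|b''|,\dive b'',|E|\in L^1(I;L^2(\mass))$ and
$$\cN_{b''}(g;f_1,f_2)+\cN_{b''}(g;f_2,f_1)=2\int_\XX g\,E(\nabla f_1,\nabla f_2)\dd\mass.$$
Indeed, after a cut-off we can assume that $b''$ has bounded support. Fix $t$ and $H\in\TestF(\XX)$, and let $\beta\defeq b''\cdot\nabla H$ and $A\defeq\|b''\|_2+\|\dive b''\|_2+\|E\|_2$. Formula \eqref{cdelta} with $f=H$ gives $|\int\beta\Delta g\dd\mass|\le CA\|\nabla g\|_2$ for all $g\in\cS$. So $\beta\in W^{1,2}(\XX)$ with $\|\nabla\beta\|_2\le CA$, and
$$\cN_{b''}(g;H,f)=\int_\XX g\,\big(2E\nabla H-\nabla\beta+\Hess H\,b''\big)\cdot\nabla f\dd\mass.$$
Thus $b''$ contributes to \eqref{expansion} only through $\omega_r$, with terms that are bounded by $CA$ and tend to $0$. The rest of the proof is unchanged.
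\end{rem}

\end{document}
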